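\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)},ref=\roman*}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\HH{{\mathbb H}}
\def\cH{\mathcal{H}} \def\cN{\mathcal{N}} \def\cO{\mathcal{O}}
\def\cV{\mathcal{V}} \def\cX{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\title[Geodesic foliations of hyperbolic manifolds]{Closed hyperbolic manifolds have no continuous geodesic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed hyperbolic manifold cannot be continuously foliated by geodesics. This was known in dimension $3$, by a theorem of Zeghib, and in higher dimensions under regularity assumptions on the foliation.
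\end{abstract}

\maketitle

\section{Introduction}

A \emph{geodesic foliation} of a Riemannian manifold $M$ is a $1$-dimensional topological foliation whose leaves are geodesics. Its tangent line field is automatically continuous, since a limit of short geodesic segments contained in plaques is contained in a plaque. No further regularity is assumed. Linear foliations of flat tori and Hopf fibrations of round spheres are examples, and so is the foliation of the upper half-space $\HH^n$ by vertical lines. We are interested in whether a closed hyperbolic manifold can have one.

For a dynamicist, an oriented geodesic foliation is a continuous section of $T^1M\to M$ whose image is invariant under the geodesic flow. The question is therefore a case of the problem, going back to Hirsch \cite{Hirsch}, of deciding which manifolds occur as invariant subsets of a hyperbolic system.

For a topologist, it is the rigid version of a quasigeodesic flow. Such flows exist on many closed hyperbolic $3$-manifolds \cite{CT,FM}. Each of their orbits can be pulled tight to a geodesic, and one asks whether the resulting geodesics can be disjoint.

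\subsection{Dimension and regularity}
In even dimensions the Euler characteristic excludes every line field. In dimension $3$, Zeghib \cite{Ze1} proved that closed hyperbolic manifolds have no continuous geodesic foliations. His work on invariant submanifolds of Anosov systems \cite{Ze2,Ze3} gives the same conclusion in every dimension when the line field is $C^1$. As far as we know, the continuous case has remained open in every odd dimension $n\geq5$.

There are two difficulties. The first is that the ideal boundary is no longer a surface, so planar separation arguments are not available. The second is that disjointness of the leaves does not give any regularity. For instance, for \emph{any} continuous function $W$, the lines
\[ t\mapsto (x,\ y+tW(x),\ t) \]
foliate $\RR^3$. Whatever regularity we use has to come from recurrence.

\subsection{Results}

\begin{thmintro}[Hyperbolic manifolds]\label{thmA}
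A closed hyperbolic manifold of dimension $n\geq 2$ has no geodesic foliation.
\end{thmintro}

The other negatively curved symmetric spaces present no additional difficulty, and the result can be stated without mentioning foliations.

\begin{thmintro}[Covering families of geodesics]\label{thmB}
Let $M$ be a closed locally symmetric space of negative curvature. Let $\Lambda\subset T^1M$ be a compact set that is invariant under the geodesic flow and projects onto $M$. Then $\Lambda$ contains two linearly independent vectors with the same base point.
\end{thmintro}

Our first step is in the spirit of the argument that Barthelm\'e, Fenley, Frankel and Potrie use to rule out double translations in hyperbolic $3$-manifolds \cite[\S5]{BFFP} (see \cite{BFFP1} for details). They use large-scale hyperbolicity to produce an invariant set that exists for topological reasons. Recurrence and an index comparison then force two center leaves to merge, which is impossible in a foliation. A related use of coarse hyperbolicity appears in Frankel's work on quasigeodesic flows \cite{Frankel}.

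Here the role of the index is played by a linking class between stable and unstable sets, which makes sense in all dimensions. Recurrence makes the linking uniform, and then too many linked leaves would force two of them to cross. This bounds the size of an unstable set sharply enough to make part of it rectifiable.

The remaining ingredients are borrowed. The principle that rectifiable invariant sets should be algebraic is Zeghib's \cite{Ze2,Ze3}. Passing to a closed family of magnified sets is in the spirit of Furstenberg's microsets \cite{Furstenberg}. The last step relies on theorems of Besicovitch--Federer and of Ratner--Mozes.

In \S\ref{s.outline} we reduce the theorems to three propositions, which are proved in \S\ref{s.linked}, \S\ref{s.key} and \S\ref{s.flat}. In \S\ref{s.limits} we discuss how far the method goes.

\section{General outline}\label{s.outline}

Fix a closed hyperbolic manifold $M=\Gamma\backslash\HH^n$, put $m=n-1$, and suppose that $M$ has a geodesic foliation. After passing to a finite cover, $M$ and the foliation are oriented. We obtain a unit vector field $X$ on $\HH^n$ with two properties:
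\begin{itemize}
\item[(X1)] $X$ is continuous and $\Gamma$-invariant.
\item[(X2)] An oriented geodesic that is tangent to $X$ at one point is tangent to $X$ everywhere.
\end{itemize}
These oriented geodesics are the \emph{leaves}. Two leaves that meet are equal. Let $E\colon\HH^n\to\partial\HH^n$ send a point to the forward endpoint of its leaf. This map is continuous, equivariant, and constant on leaves.

\subsection{Stable and unstable sets}
We use the model $\HH^n=\RR^m\times(0,\infty)$, with base point $o=(0,1)$. The group $G=\mathrm{Isom}^+(\HH^n)$ is identified with the bundle of oriented frames. The frame $g$ is based at $go$, and its first vector is tangent to the geodesic from $g0$ to $g\infty$.

Let $a_t$ be the dilation by $e^t$, let $h^s(y)$ be the translation by $y\in\RR^m$, and let $h^u(w)$ be the conjugate of $h^s(w)$ by inversion in the unit sphere. Then
\[ h^u(w)\,a_t=a_t\,h^u(e^tw),\qquad h^s(y)\,a_t=a_t\,h^s(e^{-t}y). \]

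Let $\cN\subset G$ be the set of frames whose first vector is $X$. It is closed and invariant under $g\mapsto ga_t$, and $\Gamma\backslash\cN$ is compact. The \emph{stable} and \emph{unstable sets} of $g\in\cN$ are
\[ S_g=\{y\in\RR^m: gh^s(y)\in\cN\},\qquad U_g=\{w\in\RR^m: gh^u(w)\in\cN\}. \]
They parametrize the leaves ending at $g\infty$ and the leaves starting at $g0$, respectively. They are closed, depend only on $\Gamma g$, and vary upper semicontinuously with $g$. For $v\in U_g$ we have
\[ U_{gh^u(v)a_t}=e^t(U_g-v),\qquad S_{ga_t}=e^{-t}S_g,\qquad E^{-1}(g\infty)=g\big(S_g\times(0,\infty)\big). \]
We also write
\[ j_g(w)=gh^u(w)o,\qquad \xi_g(w)=gh^u(w)\infty . \]
The map $\xi_g$ is a homeomorphism from $\RR^m$ onto $\partial\HH^n\smallsetminus\{g0\}$. A point $w$ is in $U_g$ exactly when $E(j_g(w))=\xi_g(w)$.

\begin{lema}\label{l.nocross}
If $g\in\cN$, $y\in S_g\cap U_g$ and $|y|<1$, then $y=0$.
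\end{lema}

\begin{proof}
Choose coordinates in which $g=1$, and suppose $y\neq0$. The vertical line over $y$ and the half-circle from $0$ to $y/|y|^2$ are both leaves. They cross because $|y|<1$.
\end{proof}

\subsection{Linked cycles}
All coefficients are in $\ZZ/2$. We use singular homology for pairs of open subsets of a manifold, and \v Cech homology for compact pairs. The group $\check H_p(A,A')$ is the dual of the compactly supported Alexander--Spanier cohomology $H^p_c(A\smallsetminus A')$, so its elements can be restricted to open subsets of $A\smallsetminus A'$. A map from a compact pair to an open pair induces a homomorphism, which depends only on its homotopy class. See \cite{ES,Spanier} for these facts.

For a compact set $K\subset\partial\HH^n$ put
\[ O_K=\HH^n\smallsetminus E^{-1}(K),\qquad \cH_p(K)=H_p(\HH^n,O_K). \]
An inclusion $K'\subset K$ gives a restriction map $\cH_p(K)\to\cH_p(K')$.

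Let $B\subset\RR^m$ be the open unit ball and $D$ its closure. A \emph{$p$-cycle at} $g\in\cN$ is a class
\[ C\in\check H_p(U_g\cap D,\ U_g\cap\partial D). \]
If $K\subset\xi_g(B)$ is compact, then $j_g$ maps this pair into $(\HH^n,O_K)$. We denote the image of $C$ by $C_K\in\cH_p(K)$. We say that $C$ is \emph{linked at} $v\in B$ if $C_{\{\xi_g(v)\}}\neq0$. Informally, the boundary of $C$ links the union of the leaves that end at $\xi_g(v)$. The set of such points is denoted by $L(C)$. It is contained in $U_g$.

By excision, $C_{\{\xi_g(v)\}}$ depends only on the restriction of $C$ to a neighborhood of $v$. Suppose that $v\in U_g$ and $e^{-t}<1-|v|$. Restricting $C$ to $v+e^{-t}B$ and rescaling gives a cycle $C^{v,t}$ at $gh^u(v)a_t$. Sliding along leaves does not change linking classes, so
\begin{equation}\label{e.zoom}
L(C^{v,t})=e^t\big(L(C)-v\big)\cap B .
\end{equation}

Our first proposition says that linked sets exist and are topologically large. It defines an integer $q$ which is used throughout.

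\begin{prop}\label{p.linked}
After possibly replacing $X$ by $-X$, there is an integer $q\geq m/2$ with the following properties.
\begin{enumerate}
\item Some $q$-cycle is linked at $0$.
\item If $C$ is a $q$-cycle and $v\in L(C)$, then every neighborhood of $v$ in $L(C)$ has topological dimension at least $q$.
\end{enumerate}
\end{prop}

\subsection{An upper bound on size}
The second proposition says that some linked set is metrically small.

\begin{prop}\label{p.key}
There are $g_0\in\cN$, a $q$-cycle $C_0$ at $g_0$ that is linked at $0$, and $\eps>0$, such that $L(C_0)\cap\eps B$ has finite $\frac m2$-dimensional Hausdorff measure.
\end{prop}

\subsection{No sets of critical size}
The third shows that these two bounds are incompatible.

\begin{prop}\label{p.flat}
Let $k\geq1$ be an integer. No unstable set contains a compact set of topological dimension at least $k$ and finite $k$-dimensional Hausdorff measure.
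\end{prop}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thmA}]
The set $L(C_0)$ is closed in $B$ (see \S\ref{ss.top}), so $Z=L(C_0)\cap\frac\eps2D$ is a compact subset of $U_{g_0}$. By Proposition \ref{p.linked} it has dimension at least $q$, and $q\geq m/2>0$. By Proposition \ref{p.key} its $q$-dimensional Hausdorff measure is finite. This contradicts Proposition \ref{p.flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Otherwise $\Lambda$ spans a single line at each point of $M$. This line field has closed graph, so it is continuous, and hence $\chi(M)=0$. Closed complex, quaternionic and Cayley hyperbolic manifolds have nonzero Euler characteristic by Hirzebruch proportionality. So $M$ is real hyperbolic, up to scale. Orienting the line field in a double cover gives a vector field satisfying (X1) and (X2). These are the only properties used in the proof of Theorem \ref{thmA}.
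\end{proof}

\section{Linked cycles}\label{s.linked}

\subsection{The top degree}\label{ss.top}
Singular chains are compact, so for a decreasing sequence of compact sets
\begin{equation}\label{e.cont}
\cH_p\Big(\bigcap_i K_i\Big)=\varinjlim\,\cH_p(K_i).
\end{equation}
In particular, a class that vanishes at a point vanishes on a neighborhood of that point. Hence $L(C)$ is closed in $B$.

The next lemma is a version of the standard argument for constructing orientation classes \cite[Lemma 3.27]{Hatcher}.

\begin{lema}\label{l.mv}
There is a largest integer $q$ such that $\cH_q(\{\xi\})\neq0$ for some $\xi\in\partial\HH^n$. For every compact $K$, we have $\cH_p(K)=0$ when $p>q$. A class in $\cH_q(K)$ that vanishes at every point of $K$ is zero.
\end{lema}

\begin{proof}
Suppose that $\cH_{p+1}$ vanishes on all compact sets, as it does for $p\geq n$. The Mayer--Vietoris sequence
\[ \cH_{p+1}(K_1\cap K_2)\to\cH_p(K_1\cup K_2)\to\cH_p(K_1)\oplus\cH_p(K_2) \]
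shows that a nonzero class in $\cH_p(K)$ is nonzero on some member of any finite compact cover of $K$. By repeated subdivision and \eqref{e.cont}, it is nonzero at some point.

Now argue by descending induction on $p$. The induction stops at some $q\geq0$, because $\cH_0(\partial\HH^n)=H_0(\HH^n)\neq0$.
\end{proof}

In the top degree, a cycle is carried by its linked set.

\begin{lema}\label{l.carried}
Let $p\geq q$, and let $C$ be a $p$-cycle at $g$. Then the restriction of $C$ to $(U_g\cap B)\smallsetminus L(C)$ is zero.
\end{lema}

\begin{proof}
Use $\xi_g$ to view $\RR^m$ as a subset of $\partial\HH^n$, and write $L=L(C)$. Let $\beta\in H^p_c((U_g\cap B)\smallsetminus L)$. Extend a cocycle representing $\beta$ to a compactly supported cochain on $B\smallsetminus L$. Let $K\subset B\smallsetminus L$ be a compact neighborhood of its support, and let $J\subset K$ be the support of its coboundary. Then $J\cap U_g=\emptyset$, and $\beta$ is the pullback of a class in $H^p(\partial\HH^n\smallsetminus J,\ \partial\HH^n\smallsetminus K)$. So it suffices to show that $C$ has zero image in
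\begin{equation}\label{e.JK}
H_p(\partial\HH^n\smallsetminus J,\ \partial\HH^n\smallsetminus K).
\end{equation}

The class $C_K$ vanishes at every point of $K$, so $C_K=0$ by Lemma \ref{l.mv}. Since $J$ misses $U_g$, the map $j_g$ sends $(U_g\cap D,U_g\cap\partial D)$ into $(O_J,O_K)$. In the exact sequence
\[ \cH_{p+1}(J)\to H_p(O_J,O_K)\to\cH_p(K) \]
the first group is zero. Therefore $(j_g)_*C=0$ in $H_p(O_J,O_K)$. Now apply $E$. As $E\circ j_g$ is the inclusion on $U_g$, the image of $C$ in \eqref{e.JK} is zero.
\end{proof}

\subsection{Limits of cycles}

\begin{lema}\label{l.limit}
Let $(A,A')$ and $(A_i,A_i')$ be compact pairs in $\HH^n$. Suppose that every open pair containing $(A,A')$ contains $(A_i,A'_i)$ for large $i$. Let $c_i\in\check H_q(A_i,A_i')$.

After passing to a subsequence, there is $c\in\check H_q(A,A')$ with the following property. For every open pair containing $(A,A')$, the classes $c_i$ and $c$ have the same image in its homology for all large $i$.
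\end{lema}

\begin{proof}
Write $(A,A')$ as a decreasing intersection of compact polyhedral neighborhoods. Each has finite homology, so a diagonal argument makes the image of $c_i$ in each of them eventually constant. These images define an element of the inverse limit, which is $\check H_q(A,A')$.
\end{proof}

We give the closed subsets of $B$ the Chabauty topology, which is compact and metrizable. Thus $L_i\to L$ means that every point of $L$ is a limit of points $v_i\in L_i$, and that every accumulation point in $B$ of such a sequence lies in $L$.

\begin{lema}\label{l.continuity}
Let $g_i\to g$ in $\cN$, and let $C_i$ be a $q$-cycle at $g_i$. After passing to a subsequence, there is a $q$-cycle $C$ at $g$ with $L(C_i)\to L(C)$.
\end{lema}

\begin{proof}
Apply Lemma \ref{l.limit} to the classes $(j_{g_i})_*C_i$, with limit pair $j_g(U_g\cap D,U_g\cap\partial D)$. We get a cycle $C$ at $g$ such that, for each compact $K\subset\xi_g(B)$, we have $(C_i)_K=C_K$ for large $i$.

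If $v\in L(C)$, take $K=\{\xi_g(v)\}$. Then the points $\xi_{g_i}^{-1}\xi_g(v)$ lie in $L(C_i)$ and converge to $v$. If $v\notin L(C)$, then $C_K=0$ for a compact neighborhood $K$ of $\xi_g(v)$. So $L(C_i)$ misses a fixed neighborhood of $v$ for large $i$.
\end{proof}

\subsection{Existence of a linked cycle}
The following is our analogue of the invariant set constructed in \cite[\S5]{BFFP}. We push an essential chain forward along the leaves and take a limit.

\begin{lema}\label{l.exist}
Some $q$-cycle is linked at $0$.
\end{lema}

\begin{proof}
Take a nonzero class $c\in\cH_q(\{\xi\})$. It comes from a compact polyhedral pair $(Q,Q')$ in $\HH^n$ with $\xi\notin E(Q')$. Some leaf ends at $\xi$, so there is $g_*\in\cN$ with $g_*\infty=\xi$. The sets $\xi_{g_*a_t}(D)$ shrink to $\xi$ as $t\to+\infty$, so they miss $E(Q')$ for large $t$. Put
\[ Q_t=Q\cap E^{-1}\big(\xi_{g_*a_t}(D)\big),\qquad Q_t'=Q\cap E^{-1}\big(\xi_{g_*a_t}(\partial D)\big). \]
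By restriction we get $c_t\in\check H_q(Q_t,Q_t')$, whose image in $\cH_q(\{\xi\})$ is $c$.

For $x\in Q_t$, define $w\in D$ by $E(x)=\xi_{g_*a_t}(w)$. The point $j_{g_*a_t}(w)$ is reached from $j_{g_*}(e^{-t}w)$ by moving a distance $t$ towards $E(x)$. Both $x$ and $j_{g_*}(e^{-t}w)$ lie in a fixed compact set, so $j_{g_*a_t}(w)$ is within $O(e^{-t})$ of the leaf of $x$. Let $\pi_t(x)$ be the nearest point on that leaf. The map $\pi_t$ is homotopic to the inclusion along leaves, so $(\pi_t)_*c_t$ also has image $c$.

Choose $t_i\to\infty$ and $\gamma_i\in\Gamma$ such that $g_i=\gamma_ig_*a_{t_i}$ converges to some $g\in\cN$. Any accumulation point of the sets $\gamma_i\pi_{t_i}(Q_{t_i})$ has the form $j_g(w)$ with $w\in D$. By continuity of $E$ it satisfies $E(j_g(w))=\xi_g(w)$, so $w\in U_g$. For the sets $\gamma_i\pi_{t_i}(Q'_{t_i})$ we have in addition $w\in\partial D$. So Lemma \ref{l.limit}, applied to the classes $(\gamma_i\pi_{t_i})_*c_{t_i}$, gives a $q$-cycle $C$ at $g$.

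Suppose that $C$ is not linked at $0$. Then $C_K=0$ for a compact neighborhood $K$ of $g\infty$. For large $i$, the class $(\gamma_i\pi_{t_i})_*c_{t_i}$ vanishes in $\cH_q(K)$, and $K$ contains $g_i\infty=\gamma_i\xi$. This gives $c=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.linked}]
Item (i) is Lemma \ref{l.exist}. For (ii), write $L=L(C)$, let $B'\subset B$ be an open ball around $v$, and consider the exact sequence
\[ H^q_c\big((U_g\smallsetminus L)\cap B'\big)\to H^q_c(U_g\cap B')\to H^q_c(L\cap B'). \]
Since $C$ is linked at $v$, it defines a nonzero functional on the middle group. By Lemma \ref{l.carried}, this functional vanishes on the image of the first group. Hence $H^q_c(L\cap B')\neq0$, and so $\dim(L\cap B')\geq q$.

It remains to arrange that $q\geq m/2$. If $p>q$, a $p$-cycle has no linked points, so it is zero by Lemma \ref{l.carried}. Thus $H^p_c(U_g\cap B)=0$ for every $g\in\cN$. Applying this to $ga_{-t}$ and letting $t\to\infty$ gives $H^p_c(U_g)=0$.

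Let $q^-$ be the integer that Lemma \ref{l.mv} associates with $-X$. Stable sets of $X$ are homeomorphic to unstable sets of $-X$, so $H^p_c(S_g)=0$ for $p>q^-$. On the other hand, Alexander duality gives, for a suitable $g$,
\[ 0\neq\cH_q(\{g\infty\})\cong H^{n-q}_c(S_g\times\RR)\cong H_c^{m-q}(S_g). \]
Therefore $q+q^-\geq m$, and one of $q$, $q^-$ is at least $m/2$.
\end{proof}

\section{The key proposition}\label{s.key}

In this section we prove Proposition \ref{p.key}. The idea is as follows. Linked points at mutual distance $e^{-2t}$ give leaf segments of length $2t$. We will show that a definite proportion of these segments have midpoints at mutual distance at least a constant times $e^{-t}$ in $M$. There is room for only about $e^{mt}$ such segments.

\subsection{Recurrence}
Let $\cX$ be the set of pairs $(\Gamma g,L(C))$, where $g\in\cN$ and $C$ is a $q$-cycle at $g$ that is linked at $0$. By Lemmas \ref{l.exist} and \ref{l.continuity}, it is a nonempty compact metrizable space.

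A \emph{move} at $z=(\Gamma g,L)$ is a pair $(v,t)$ with $v\in L$ and $e^{-t}<1-|v|$. Its result is
\[ z\cdot(v,t)=\big(\Gamma gh^u(v)a_t,\ e^t(L-v)\cap B\big), \]
which lies in $\cX$ by \eqref{e.zoom}. Moves have two useful properties.
\begin{itemize}
\item They compose: $(v,t)$ followed by $(v',t')$ is the move $(v+e^{-t}v',t+t')$.
\item They persist: if $z_i\to z$ and $(v,t)$ is a move at $z$, then there are moves $(v_i,t)$ at $z_i$, for large $i$, with $v_i\to v$ and $z_i\cdot(v_i,t)\to z\cdot(v,t)$.
\end{itemize}
By Zorn's lemma there is a minimal nonempty closed set $\cX_0\subset\cX$ that is invariant under all moves.

\begin{lema}\label{l.return}
For every nonempty open subset of $\cX_0$ there is $T_0$ such that each $z\in\cX_0$ can be taken into that subset by a move $(v,t)$ with $t\leq T_0$.
\end{lema}

\begin{proof}
By the two properties, the closure of the set of results of moves at $z$ is invariant. So it equals $\cX_0$, and some move takes $z$ into the given open set. By persistence, the same value of $t$ works for all points near $z$. Compactness gives $T_0$.
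\end{proof}

From now on we fix a point $(\Gamma g_0,L(C_0))$ of $\cX_0$.

\subsection{Nearby leaves are forced to meet}
We first choose some constants. Let $0<r<1$ be so small that every nontrivial element of $\Gamma$ moves every point by more than $100r$.

By Lemma \ref{l.nocross}, the compact set $U_{g_0}\cap\partial(rD)$ is disjoint from $S_{g_0}$. By upper semicontinuity there are a compact polyhedron $Y\subset\RR^m$, a number $0<\delta<r$, and a neighborhood $\cO$ of $g_0$ in $G$, such that
\begin{equation}\label{e.Y}
U_g\cap\partial(rD)\subset Y\quad\text{and}\quad \operatorname{dist}(Y,S_g)>3\delta\qquad\text{for all }g\in\cN\cap\Gamma\cO .
\end{equation}
We also require that $d(go,g_0o)<r$ for $g\in\cO$.

The \emph{type} of a $q$-cycle at a frame of $\cN\cap\Gamma\cO$ is the image in $H_q(\RR^m,Y)$ of its restriction to $rB$. There are only finitely many types.

For $k\in G$ near the identity and $b\in\RR^m$ small, the geodesic of the frame $kh^u(b)$ crosses the horosphere $\RR^m\times\{1\}$ near $o$, at a point $(\psi(k,b),1)$. The function $\psi$ is smooth. Since the geodesic of $h^u(b)$ is the half-circle from $0$ to $b/|b|^2$, the derivative of $\psi$ in $b$ at $(1,0)$ is the identity. So there is a neighborhood $\cV$ of the identity in $G$ such that, for $k\in\cV$ and all sufficiently small $b$ (uniformly in $k$),
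\begin{equation}\label{e.psi}
|\psi(k,b)-\psi(k,0)-b|\leq\delta|b|,\qquad |\psi(k,0)|\leq2\,d(ko,o),\qquad d(ko,o)<r .
\end{equation}

\begin{lema}\label{l.meet}
The following holds for all large $t$. Let $x,x'\in\cN$ satisfy:
\begin{enumerate}
\item $x'^{-1}x\in\cV$ and $d(xo,x'o)\leq\delta e^{-t}$;
\item the frames $x'a_{-t}$, $x'a_t$ and $xa_t$ lie in $\Gamma\cO$;
\item there are $q$-cycles $C$ at $xa_t$ and $C'$ at $x'a_t$ of the same type, and $C'$ is linked at $0$.
\end{enumerate}
Then there is $b\in U_x$ with $|b|\leq re^{-t}$ and $\xi_x(b)=x'\infty$. Moreover,
\[ d\big(xa_{-t}o,\ x'a_{-t}o\big)\leq7r . \]
\end{lema}

\begin{proof}
Choose coordinates in which $x'=1$, so that $x\in\cV$. Define $\Theta\colon\RR^m\to\HH^n$ by $\Theta(y)=(e^{-t}y,1)$. Then
\[ \Theta^{-1}\big(E^{-1}(\infty)\big)=e^tS_{x'}=S_{x'a_{-t}}. \]
Call this set $S$. By \eqref{e.Y}, it is at distance more than $3\delta$ from $Y$.

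For $w\in rD$ put
\[ \rho(w)=e^t\psi(x,e^{-t}w),\qquad \rho'(w)=e^t\psi(1,e^{-t}w). \]
By \eqref{e.psi}, both maps are within $3\delta$ of the identity. So the linear homotopy from $\rho$ to the identity keeps $U_{xa_t}\cap\partial(rD)$ away from $S$. The same holds for $\rho'$ and $U_{x'a_t}\cap\partial(rD)$. Restrict $C$ and $C'$ to $rB$. Then $\rho_*C$ and $\rho'_*C'$ are both equal to the image of the common type in $H_q(\RR^m,\RR^m\smallsetminus S)$.

For $w\in U_{x'a_t}\cap rD$, the points $\Theta\rho'(w)$ and $j_{x'a_t}(w)$ lie on the same leaf. Hence $\Theta_*\rho'_*C'=C'_{\{\infty\}}$, which is nonzero. It follows that $\rho_*C\neq0$. In particular $\rho(w)\in S$ for some $w\in U_{xa_t}\cap rD$.

Put $b=e^{-t}w\in U_x$. The leaf of $xh^u(b)$ passes through $\Theta\rho(w)\in E^{-1}(\infty)$. So it is the vertical line over $e^{-t}\rho(w)$, and $\xi_x(b)=\infty$.

Finally, $|\rho(w)|\leq4r$, and the point $xh^u(b)o$ of this vertical line is within $2r$ of $o$. Moving down by $t$, we find that $xh^u(b)a_{-t}o$ is within $6r$ of $(0,e^{-t})=x'a_{-t}o$. It equals $xa_{-t}h^u(e^{-t}b)o$, so it is also within $r$ of $xa_{-t}o$.
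\end{proof}

\subsection{The count}

\begin{proof}[Proof of Proposition \ref{p.key}]
Choose an open neighborhood $\cO_0$ of $g_0$ and $0<\eps<1/4$ such that
\[ \cO_0\,a_\tau\subset\cO\ \text{ for }|\tau|\leq2\eps,\qquad g_0h^u(v)\in\cO_0\ \text{ for }|v|\leq2\eps . \]
Let $T_0$ be given by Lemma \ref{l.return} for the set of points of $\cX_0$ whose frame lies in $\Gamma\cO_0$. Partition $\Gamma\backslash G$ into finitely many \emph{cells}, so small that whenever $\Gamma x$ and $\Gamma x'$ lie in one cell, $x'^{-1}\gamma x\in\cV$ for some $\gamma\in\Gamma$.

Let $T$ be large, and let $v_1,\dots,v_N\in L(C_0)\cap\eps B$ be at mutual distance at least $3e^{-T}$. We will show that
\begin{equation}\label{e.count}
N\leq\mathrm{const}\cdot e^{mT/2},
\end{equation}
where constants do not depend on $T$. Taking a maximal such set, we can then cover $L(C_0)\cap\eps B$ by $\mathrm{const}\cdot e^{mT/2}$ balls of radius $3e^{-T}$. This proves the proposition.

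\smallskip
\emph{Step 1: returning to $\cO$.}
Apply the move $(v_i,T)$, followed by a move given by Lemma \ref{l.return}. We get $v_i'\in L(C_0)$ and $T_i\in[T,T+T_0]$ with
\[ |v_i'-v_i|<e^{-T},\qquad g_0h^u(v_i')a_{T_i}\in\Gamma\cO_0 . \]
In particular $|v_i'|\leq2\eps$, and $|v_i'-v_j'|>e^{-T}$ for $i\neq j$. Keeping a definite proportion of the indices, we may assume that all $T_i$ lie in one interval $[2t-\eps,2t]$, where $T\leq2t\leq T+T_0+\eps$.

Consider the frames
\[ x_{i,\tau}=g_0h^u(v_i')\,a_{t+\tau},\qquad \tau\in[0,\eps]\cap e^{-t}\ZZ . \]
They satisfy $x_{i,\tau}a_{-t}\in\cO$ and $x_{i,\tau}a_t\in\Gamma\cO$. At $x_{i,\tau}a_t$ we have the cycle $C_0^{v_i',\,2t+\tau}$, which is linked at $0$. By the pigeonhole principle, there is a family of at least $\mathrm{const}\cdot Ne^t$ of these frames that lie in one cell and whose cycles all have one type.

\smallskip
\emph{Step 2: separation.}
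We claim that the base points of two distinct frames $x=x_{i,\tau}$ and $x'=x_{j,\tau'}$ of this family are more than $\delta e^{-t}$ apart in $M$. Suppose instead that $d(\gamma xo,x'o)\leq\delta e^{-t}$ for some $\gamma\in\Gamma$.

Since the frames lie in one cell, $x'^{-1}\gamma'x\in\cV$ for some $\gamma'\in\Gamma$. Then $d(\gamma xo,\gamma'xo)<2r$, so $\gamma'=\gamma$. Thus Lemma \ref{l.meet} applies to $\gamma x$ and $x'$. It gives
\[ d(\gamma xa_{-t}o,\ x'a_{-t}o)\leq7r . \]
Both $xa_{-t}$ and $x'a_{-t}$ lie in $\cO$. So $\gamma$ moves $g_0o$ by at most $9r$, and therefore $\gamma=1$.

The lemma also gives $b$ with $|b|\leq re^{-t}$ and $\xi_x(b)=x'\infty$. This equality says that
\[ \xi_{g_0}(v_i'+e^{-t-\tau}b)=\xi_{g_0}(v_j'). \]
Hence $|v_i'-v_j'|\leq re^{-2t}<e^{-T}$, which forces $i=j$. But then $xo$ and $x'o$ lie on one leaf, at distance $|\tau-\tau'|\geq e^{-t}>\delta e^{-t}$. This contradiction proves the claim.

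\smallskip
\emph{Step 3: volume.}
A $\delta e^{-t}$-separated subset of $M$ has at most $\mathrm{const}\cdot e^{nt}$ points. So $Ne^t\leq\mathrm{const}\cdot e^{nt}$. Since $n-1=m$ and $2t\leq T+T_0+\eps$, this is \eqref{e.count}.
\end{proof}

\section{Sets of critical size}\label{s.flat}

We now prove Proposition \ref{p.flat}. A set as in its statement has a tangent plane somewhere, and magnifying it produces a straight line in an unstable set. We then show that there are no such lines.

\subsection{Tangent planes}
The following lemma is essentially due to Federer \cite{Federer}. We recall the argument.

\begin{lema}\label{l.tangent}
Let $Z\subset\RR^m$ be a compact set of topological dimension at least $k\geq1$ and finite $k$-dimensional Hausdorff measure. Then there are $v\in Z$ and a $k$-dimensional linear subspace $P$ such that
\[ \operatorname{dist}\big(w,\ e^t(Z-v)\big)\to0\quad\text{as }t\to+\infty,\ \text{ for every }w\in P . \]
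\end{lema}

\begin{proof}
Suppose that $Z$ meets every $k$-dimensional $C^1$ submanifold in a null set. Then $Z$ is purely $k$-unrectifiable \cite[Theorem 15.21]{Mattila}. The Besicovitch--Federer theorem \cite[Theorem 18.1]{Mattila} says that a purely $k$-unrectifiable measurable set of finite $k$-dimensional measure projects to a null set in almost every $k$-plane. So we can choose orthonormal coordinates in which the projections of $Z$ to all coordinate $k$-planes are null.

Almost every translate of $Z$ then consists of points with at most $k-1$ rational coordinates. The set of all such points has dimension $k-1$ \cite[Chapter IV]{HW}, which is a contradiction.

So $Z$ meets some $k$-dimensional $C^1$ submanifold in a set of positive measure. Let $v$ be a density point of this set in the submanifold, and let $P$ be the tangent space at $v$.
\end{proof}

\subsection{No straight lines}
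We use the following consequence of Ratner's measure classification \cite{Ratner}. It is the case of the main theorem of \cite{Mozes} in which the epimorphic subgroup is a Borel subgroup.

\begin{teo}[Ratner, Mozes]\label{t.mozes}
Let $H<G$ be a connected subgroup isomorphic to $\mathrm{PSL}_2(\RR)$, and let $H_+<H$ be a Borel subgroup. Every $H_+$-invariant probability measure on $\Gamma\backslash G$ is $H$-invariant.
\end{teo}

\begin{lema}\label{l.noline}
No unstable set contains a line through the origin.
\end{lema}

\begin{proof}
Suppose that $\ell\subset U_g$ is such a line. Let $H\cong\mathrm{PSL}_2(\RR)$ be the group generated by $h^s(\ell)$, $h^u(\ell)$ and the dilations. It acts as the group of orientation-preserving isometries of the hyperbolic plane $\ell\times(0,\infty)$. Let
\[ H_+=\{h^u(w)a_t: w\in\ell,\ t\in\RR\}. \]

We have $gH_+\subset\cN$. Since $H_+$ is amenable, the closure of $\Gamma gH_+$ in the compact set $\Gamma\backslash\cN$ carries an $H_+$-invariant probability measure. By Theorem \ref{t.mozes}, its support is $H$-invariant. So $g'H\subset\cN$ for some $g'$.

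The group $H$ contains the rotations of $\ell\times(0,\infty)$ about $o$. Thus $\cN$ contains frames based at $g'o$ with different first vectors, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.flat}]
Suppose that $Z\subset U_g$ is such a set, and let $v$ and $P$ be given by Lemma \ref{l.tangent}. The unstable set of $gh^u(v)a_t$ contains $e^t(Z-v)$. Let $\Gamma g'$ be an accumulation point of $\Gamma gh^u(v)a_t$ as $t\to+\infty$. By upper semicontinuity, $P\subset U_{g'}$. This contradicts Lemma \ref{l.noline}.
\end{proof}

\section{Extensions and limits of the method}\label{s.limits}

\subsection{Quasigeodesic flows}
Consider a flow on a closed hyperbolic manifold whose lifted orbits are uniform quasigeodesics. Send each point of $\HH^n$ to the nearest point of the geodesic that shadows its orbit. This map is continuous and equivariant, so it descends to a map of $M$ that is homotopic to the identity, and hence onto. The shadowing geodesics therefore cover $M$, and their tangent vectors form a compact invariant set. By Theorem \ref{thmB}, two of them cross in $\HH^n$.

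Our argument does not obstruct quasigeodesic flows themselves, since Lemmas \ref{l.nocross} and \ref{l.meet} depend on the geodesics being disjoint. It says nothing about whether such flows exist in dimension $5$ or higher.

\subsection{Cusps}
Compactness is used to take limits of cycles and to get the uniform return time in Lemma \ref{l.return}. For a manifold of finite volume one would need to control leaves that make long excursions into the cusps, and the top degree $q$ might be attained only at parabolic points. We have not treated this case.

\subsection{Variable curvature}
The arguments of \S\ref{s.linked} are topological, but the later ones use constant curvature in an essential way. The count in \S\ref{s.key} relies on the geodesic flow acting on horospheres by similarities, and \S\ref{s.flat} relies on homogeneous dynamics. We do not know whether a closed manifold of variable negative curvature can have a continuous geodesic foliation.

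\end{document}
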